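\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\ave}[1]{\langle #1\rangle}
\newcommand{\nuv}{\nu_{\parallel}}
\newcommand{\nuh}{\nu_{\perp}}
\newcommand{\Prob}{\mathrm{Prob}}

\title{Exact Order-Parameter Distribution and Critical Exponents for
Branching Annihilating Random Walks with Conserved Parity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Jensen [Phys.\ Rev.\ E {\bf 50}, 3623 (1994)] conjectured rational
exponents for one-dimensional branching annihilating random walks with an
even number of offspring. I introduce a family of such walks, including
mirror-symmetric ones with two and four offspring, for which the whole
distribution of the order parameter can be found exactly. On a ring of odd
length $L$ the stationary particle number has the law of an $L$-step biased
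random walk conditioned to end above its starting point. This gives
$p_c=\frac12$, $\beta=1$, $\nuh=2$, $\gamma=0$, and the finite-size scaling
functions in closed form. On the infinite line, the particle-number
distributions for even and odd seeds are related exactly at every time. In
particular, a critical cluster grown from a pair contains on average exactly
two particles at all times, so $\eta=0$. The proofs rest on a supersymmetry
that changes the length of the lattice. The ratio $\nuv/\nuh$ is not
determined.
\end{abstract}

\section{Introduction}

Continuous transitions into an absorbing state usually have the exponents of
directed percolation \cite{dp}. The best known exception in one dimension is
the parity-conserving (PC) class, found by Grassberger, Krause and von der
Twer \cite{gkt}. Its standard representative is the branching annihilating
random walk (BAW) of Takayasu and Tretyakov \cite{tt} with four offspring.
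Particles hop with probability $p$, branch with probability $1-p$, and
annihilate in pairs. Below a critical value $p_c$ the stationary density
behaves as $(p_c-p)^\beta$ and its fluctuations as $(p_c-p)^{-\gamma}$. The
characteristic length and time diverge with exponents $\nuh$ and $\nuv$. At
$p_c$ a pair of particles survives to time $t$ with probability
$P(t)\propto t^{-\delta}$, and the mean population grows as $t^{\eta}$. For a
single initial particle it grows as $t^{\eta'}$.

Jensen \cite{jensen} simulated this model and conjectured that
$\eta=\gamma=0$, $\beta/\nuh=\frac12$ and $\nuv/\nuh=\frac74$. He also
proposed $\beta=\frac{13}{14}$ and $\nuh=\frac{13}{7}$, which fitted his data
better than $\beta=1$ and $\nuh=2$. Park \cite{park13,park20} excluded the
value $\frac74$ and estimated $\beta=1.020(5)$. The most precise simulations,
by Grassberger \cite{gr25}, give $\eta=0.0000(1)$, $\beta/\nuh=0.5000(1)$,
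$\beta\simeq1.000$ and $\nuv/\nuh=1.74106(3)$. Some exponents thus appear to
be simple numbers while others do not. Renormalization-group calculations
\cite{ct,canet} are only approximate in one dimension. The vanishing of
$\eta$ is listed as an open problem in Ref.~\cite{open}, and
Ref.~\cite{gr25} remarks that no solvable member of the class has been found.

In this paper I study a BAW in which particles hop by two sites. For this
model I derive the stationary distribution of the particle number for every
$p$ and every odd system size (Theorem~\ref{th:ring}). The static exponents
and their scaling functions follow from it. I also derive identities for
spreading from a seed which hold at all times (Theorem~\ref{th:line}), and
the ultimate survival probability (Theorem~\ref{th:surv}). No scaling
hypothesis enters these theorems. They remain true, without any change in the
formulas, when the moves are biased and when the four-offspring processes of
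Section~\ref{sec:four} are added.

The rule of Ref.~\cite{tt} is not itself a member of the solvable family.
Carrying the exponents over to it requires the usual assumption of
universality, which I do not prove.

\section{The model and its supersymmetry}

\subsection{Evolution rules}

Each site of a line or ring holds at most one particle. Consecutive particles
are separated by an even number of empty sites, possibly zero. Fix $0<p<1$
and $0\le r\le1$, and put
\[
 q=1-p,\qquad \Delta=q-p .
\]
At unit rate each particle chooses a side, the right with probability $r$ and
the left otherwise. If the adjacent site on that side is occupied, the two
particles annihilate with probability $p$. If it is empty, so is the next
site. The particle then jumps two sites with probability $p$, or fills both
sites with offspring with probability $q$. The case $r=\frac12$ is mirror
symmetric.

These rules keep all gaps even. I write $A$ for a particle and group the
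empty sites into dimers $D$. The moves directed to the right are
\begin{equation}
 AD\xrightarrow{\;p\;}DA,\qquad AD\xrightarrow{\;q\;}AAA,\qquad
 AA\xrightarrow{\;p\;}D . \label{eq:rules}
\end{equation}
A configuration is thus a tiling by $A$'s and $D$'s. On a ring of length $L$
the particle number $N$ has the parity of $L$. An even ring has two absorbing
states, namely its two dimer coverings. There is no detailed balance, since
an isolated pair can disappear but cannot be created.

Apart from the symmetry derived below, the proofs use only two properties.
\begin{itemize}
\item[(a)] Moves have bounded range and rate, and each needs a particle.
\item[(b)] Two consecutive particles can always be brought together by hops
and then annihilated. The rates of these steps have a positive lower bound.
\end{itemize}

\subsection{A symmetry that changes the length}

Let $|w|$ be the length of a word $w$ in the letters $A$ and $D$, where
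$|A|=1$ and $|D|=2$. Let $V_L$ be the real vector space spanned by the words
of length $L$, subject to the relations
\begin{equation}
 uv=(-1)^{|u||v|}\,vu . \label{eq:cyc}
\end{equation}
Given a ring configuration $c$, choose a site $x$ at which a tile begins,
read off the word $w$ starting there, and set $[c]=(-1)^{x(L-1)}w$. By
Eq.~(\ref{eq:cyc}) this element of $V_L$ does not depend on $x$. The map
$c\mapsto[c]$ extends linearly to probability distributions. For odd $L$ it
just forgets the origin of the ring. For even $L$, shifting $c$ by one site
reverses the sign of $[c]$.

For words $u$ and $v$, define the substitution operator $(u\to v)$ as a sum
over all occurrences of $u$ around the ring. For each occurrence one uses
Eq.~(\ref{eq:cyc}) to bring the word to the form $aub$, and then replaces
\begin{equation}
 aub\;\longmapsto\;(-1)^{|a|(|v|-|u|)}\,avb . \label{eq:sub}
\end{equation}
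The result does not depend on where the ring is cut: moving $a$ to the back,
substituting, and moving $a$ to the front again gives exactly the sign in
Eq.~(\ref{eq:sub}). The notation is extended linearly in $v$.

Substitutions that preserve the length carry no sign. The master equation
therefore induces on $V_L$ the evolution $e^{tW}$, where
$W=rW_++(1-r)W_-$,
\begin{equation}
 W_+=(AD\to p\,DA+q\,AAA-AD)+(AA\to p\,D-p\,AA), \label{eq:W}
\end{equation}
and $W_-=RW_+R$, with $R$ the reversal of words.

Define the supercharge $Q:V_L\to V_{L+1}$ by
\begin{equation}
 Q=(A\to q\,AA-p\,D).
\end{equation}
Since $Q$ acts on single letters, Eq.~(\ref{eq:sub}) also defines it on open
words, that is, before the relations (\ref{eq:cyc}) are imposed. There it
obeys $Q(uv)=(Qu)v+(-1)^{|u|}u\,Qv$. For example,
\begin{equation}
 Q(AA)=p\,(AD-DA). \label{eq:QAA}
\end{equation}

\begin{lemma}\label{lem:G}
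On $V_L$ one has $Q^2=0$. Let $m\ge1$, let $g$ be a linear combination of
open words of length $2m$, and put $G=(AD^m\to g)$. Then
\begin{equation}
 QG+GQ=(AD^m\to Qg-q\,Ag)+p\sum_{i+j=m-1}(AD^iAD^j\to g), \label{eq:QG}
\end{equation}
and this operator commutes with $Q$.
\end{lemma}

\begin{proof}
On open words the product rule gives $Q^2(uv)=(Q^2u)v+u\,Q^2v$. Also $Q^2D=0$
and, by Eq.~(\ref{eq:QAA}), $Q^2A=pq(AD-DA)$. By induction
$Q^2w=pq(wD-Dw)$ for every word $w$, and this vanishes under
Eq.~(\ref{eq:cyc}).

Both $Q$ and $G$ change the length by one. When they act on disjoint sets of
letters, the two orders have opposite signs and cancel in $QG+GQ$. Three
kinds of terms remain.
\begin{enumerate}
\item $Q$ acts on a letter produced by $G$. This sends $aAD^mb$ to $a(Qg)b$.
\item $G$ uses a particle of the pair produced by $Q$. It must be the second
one, because a $D$ has to follow. This sends $aAD^mb$ to
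$q(-1)^{|a|}(-1)^{|a|+1}aAgb=-q\,aAgb$.
\item $G$ uses the dimer produced by $Q$. This sends $aAD^iAD^jb$, with
$i+j=m-1$, to $(-p)(-1)^{|a|+1}(-1)^{|a|}agb=p\,agb$.
\end{enumerate}
Their sum is Eq.~(\ref{eq:QG}). Finally, $Q^2=0$ gives
$Q(QG+GQ)=QGQ=(QG+GQ)Q$.
\end{proof}

\begin{lemma}\label{lem:comm}
$QW=WQ$ for all $p$ and $r$.
\end{lemma}

\begin{proof}
Take $m=1$ and $g=D-AA$. By Eq.~(\ref{eq:QAA}),
\[
 Qg-q\,Ag=p\,(DA-AD)+q\,(AAA-AD).
\]
The operator (\ref{eq:QG}) is then $W_+$, which therefore commutes with $Q$.
In a word $aAb$ of length $L$ we have $|a|+|b|=L-1$, so $QR=(-1)^{L-1}RQ$ on
$V_L$. Hence $W_-=RW_+R$ commutes with $Q$ as well.
\end{proof}

\subsection{An identity between odd and even rings}

Let $L=2k-1\ge3$. Let $P_1^L(n,t)$ be the probability of finding $n$
particles at time $t$ on a ring of $L$ sites, starting from one particle. Let
$\ave{\cdot}_2^{L+1}$ be the average at time $t$ on a ring of $L+1$ sites,
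starting from two particles at sites $0$ and $1$. On the even ring, let $M$
be the number of dimers that begin at even sites minus the number that begin
at odd sites.

\begin{theorem}\label{th:master}
For all $t\ge0$ and all even $n\ge0$,
\begin{multline}
 q\,\ave{M\delta_{N,n}}_2^{L+1}-pk\,\delta_{n,0}\\
 =q\Bigl(k-\frac n2\Bigr)P_1^L(n-1,t)-p\Bigl(k+\frac n2\Bigr)P_1^L(n+1,t).
 \label{eq:master}
\end{multline}
\end{theorem}

\begin{proof}
The observable $M\delta_{N,n}$ changes sign under a shift by one site. It
therefore defines a linear functional $M_n$ on $V_{L+1}$. In a word, a dimer
preceded by $i$ particles contributes $(-1)^i$ to $M$.

Let $w$ be a word of length $L$, with $N$ particles and $d=(L-N)/2$ dimers.
In $Qw$ the $j$th particle is replaced with sign $(-1)^{j-1}$, and everything
to its right moves by one site. For either kind of replacement, a dimer of
$w$ preceded by $i$ particles contributes in total
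\[
 (-1)^i\Bigl[\sum_{j=i+1}^{N}(-1)^{j-1}-\sum_{j=1}^{i}(-1)^{j-1}\Bigr]=1 .
\]
Indeed $N$ is odd, so the two sums are $1$ and $0$ for even $i$, and $0$ and
$1$ for odd $i$. When the $j$th particle is replaced by a dimer, the new
dimer contributes a further $(-1)^{j-1}(-1)^{j-1}=1$. Thus
\begin{equation}
 M_n(Qw)=q\,d\,\delta_{N,n-1}-p\,(d+N)\,\delta_{N,n+1}. \label{eq:MQ}
\end{equation}
This depends on $w$ only through $N$. In the first term $d=k-n/2$, and in the
second $d+N=k+n/2$.

The empty ring does not evolve, so Lemma~\ref{lem:comm} gives
\[
 q\,e^{tW}AAD^{k-1}-p\,D^k=e^{tW}Q\,AD^{k-1}=Q\,e^{tW}AD^{k-1}.
\]
Applying $M_n$ and using Eq.~(\ref{eq:MQ}) proves the theorem.
\end{proof}

The next two sections take the limits $L\to\infty$ and $t\to\infty$ of
Eq.~(\ref{eq:master}).

\section{Time-dependent behavior}\label{sec:td}

On the infinite line, subscripts $1$ and $2$ refer to a start from one
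particle and from two adjacent particles. Let $P_i(n,t)$ be the distribution
of $N$, and $\bar n_i(t)$ its mean over all realizations. The survival
probability is $P(t)=1-P_2(0,t)$. For an even cluster with particles at
$x_1<\dots<x_N$, let
\[
 Y=(x_2-x_1)+(x_4-x_3)+\dots+(x_N-x_{N-1}),
\]
with $Y=0$ if $N=0$. When particles are viewed as walls between the two dimer
coverings, $Y$ is the total length of the reversed domains.

\begin{theorem}\label{th:line}
For all $p$, all $t\ge0$ and all even $n\ge0$,
\begin{align}
 qP_2(n,t)&=p\,\delta_{n,0}+qP_1(n-1,t)-pP_1(n+1,t), \label{eq:dist}\\
 q\,\ave{Y\delta_{N,n}}_2&=\frac n2\,\bigl[qP_1(n-1,t)+pP_1(n+1,t)\bigr],
 \label{eq:Y}\\
 \bar n_2(t)&=2+\frac{\Delta}{q}\,\bigl[\bar n_1(t)-1\bigr]. \label{eq:mean}
\end{align}
In particular, at $p=\frac12$ and for every $t$,
\begin{align}
 \bar n_2(t)&=2, \label{eq:two}\\
 P_1(m,t)&=\Prob_2\{N>m\}\qquad(m\ge1\text{ odd}), \label{eq:tail}\\
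 \ave{Y}_2&=\tfrac14\ave{N^2}_2=\bar n_1(t). \label{eq:frac}
\end{align}
\end{theorem}

\begin{proof}
Let $I_t$ be the smallest interval containing all sites occupied up to time
$t$. By (a), its ends advance by bounded steps at a bounded rate. Its growth
is therefore stochastically bounded by a constant times a Poisson variable
with mean proportional to $t$, uniformly in $p$. In particular $N$ and $Y$
have finite moments.

For large $L$ the ring and line processes can be run with the same moves as
long as $|I_t|\le L/2$. At fixed $t$ this fails with a probability that
decays faster than any power of $L$. When it does not fail, the dimers that
begin at odd sites are those between $x_{2i-1}$ and $x_{2i}$. There are
$(Y-N/2)/2$ of them, out of $k-N/2$ dimers in all. Hence $M=k-Y$.

Substituting this into Eq.~(\ref{eq:master}) gives a relation
$k\alpha_1+\alpha_0=o(1)$ as $k\to\infty$, where $\alpha_1$ and $\alpha_0$
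involve only the line processes. Both must vanish. The equation $\alpha_1=0$
is Eq.~(\ref{eq:dist}), and $\alpha_0=0$ is Eq.~(\ref{eq:Y}).

Multiplying Eq.~(\ref{eq:dist}) by $n$ and summing gives
\begin{equation}
 q\bar n_2=q(\bar n_1+1)-p(\bar n_1-1)=1+\Delta\,\bar n_1, \label{eq:mean2}
\end{equation}
which is Eq.~(\ref{eq:mean}).

Now let $p=q$. Summing Eq.~(\ref{eq:dist}) over even $n>m$ gives
Eq.~(\ref{eq:tail}). Summing Eq.~(\ref{eq:Y}) over $n$ gives
$\ave Y_2=\bar n_1$. The positive odd numbers below an even number $N$ add up
to $N^2/4$, so Eq.~(\ref{eq:tail}) gives $\bar n_1=\ave{N^2}_2/4$.
\end{proof}

I show below that $p=\frac12$ is the critical point. Equation~(\ref{eq:two})
then says that $\eta=0$, with no corrections to scaling.
Equation~(\ref{eq:frac}) equates a length to the square of a particle number.
It is a finite-time form of the statement that the cluster has fractal
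dimension $\frac12$.

\section{Finite-size scaling analysis}

A ring of odd length can never become empty, so it has a true steady state
and no restriction to surviving samples is needed.

\subsection{The stationary distribution}

Let $S_L$ be the sum of $L$ independent steps, each equal to $+1$ with
probability $q$ and to $-1$ with probability $p$.

\begin{theorem}\label{th:ring}
On a ring of odd length $L\ge3$ the stationary state is unique. For every $p$
and $r$, its particle number has the distribution
\begin{equation}
 \Pi_L(m)=\Prob\{S_L=m\mid S_L>0\}
 =\frac1{Z_L}\binom{L}{\frac{L+m}2}q^{\frac{L+m}2}p^{\frac{L-m}2},
 \label{eq:Pi}
\end{equation}
where $m=1,3,\dots,L$ and $Z_L=\Prob\{S_L>0\}$.
\end{theorem}

\begin{proof}
By (b), every configuration can be reduced to one particle. Steps of length
two take that particle to any site of an odd ring. The finite Markov chain
thus has a single closed class. Its stationary state is unique, and
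$P_1^L(m,t)\to\Pi_L(m)$.

On the ring of $L+1$ sites, (b) shows that the process is absorbed with
probability one. For $n\ge2$ the left side of Eq.~(\ref{eq:master}) therefore
tends to zero as $t\to\infty$, and
\begin{equation}
 q\,(L-n+1)\,\Pi_L(n-1)=p\,(L+n+1)\,\Pi_L(n+1). \label{eq:rec}
\end{equation}
The binomial weights in Eq.~(\ref{eq:Pi}) satisfy this recursion, which
determines $\Pi_L$ up to normalization.
\end{proof}

The particle number is not a Markov process by itself, because the rates at
which it changes depend on the number of adjacent pairs. It is the symmetry
$Q$ that produces a closed equation for its stationary law.

Summing Eq.~(\ref{eq:rec}) over $n=2,4,\dots,L+1$, with weights $1$ and $n$,
gives
\begin{equation}
 \ave N=\Delta L+p\,(L+1)\,\Pi_L(1),\qquad
 \ave{N^2}=L+\Delta\,(L-1)\ave N . \label{eq:mom}
\end{equation}
At $p=\frac12$ the second moment is exactly $L$.

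\subsection{Scaling functions}

Let $\rho=\ave N/L$ be the density and $\chi=(\ave{N^2}-\ave N^2)/L$ its
fluctuation. As in Ref.~\cite{jensen}, the finite-size exponents are defined
by
\begin{equation}
 \rho\simeq L^{-\beta/\nuh}f(\Delta L^{1/\nuh}),\qquad
 \chi\simeq L^{\gamma/\nuh}h(\Delta L^{1/\nuh}). \label{eq:fss}
\end{equation}
Write $\varphi$ and $\Phi$ for the standard normal density and distribution
function.

\begin{corollary}\label{cor:fss}
Let $L\to\infty$ through odd values, with $\Delta\sqrt L\to x\in\mathbb R$.
Then $N/\sqrt L$ converges in distribution, and with all moments, to the law
with density $\varphi(s-x)/\Phi(x)$ on $s>0$. In particular,
\begin{equation}
 \sqrt L\,\rho\to f(x)=x+\frac{\varphi(x)}{\Phi(x)},\qquad
 \chi\to h(x)=1+xf(x)-f(x)^2. \label{eq:fh}
\end{equation}
\end{corollary}

\begin{proof}
By the central limit theorem, $S_L/\sqrt L$ tends to a normal variable with
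mean $x$ and unit variance. The steps are bounded, so each moment of
$S_L/\sqrt L$ stays bounded. Also $Z_L\to\Phi(x)>0$. The conditional law and
its moments therefore converge. The first two moments of the limit are $f(x)$
and $1+xf(x)$.
\end{proof}

Thus Eq.~(\ref{eq:fss}) holds with
\[
 \beta/\nuh=\tfrac12,\qquad \nuh=2,\qquad \gamma=0 .
\]
At $p=\frac12$ the scaled order parameter is half-normal, and
\begin{equation}
 \rho\simeq\sqrt{\frac{2}{\pi L}},\qquad \chi\to1-\frac2\pi,\qquad
 \frac{\ave{N^2}}{\ave N^2}\to\frac\pi2 . \label{eq:crit}
\end{equation}

The same function $f$ appears in the even sector. Let $\Omega_L$ be the
probability that a pair on a ring of $L+1$ sites ends in the dimer covering
opposite to the one it started in. For $n=0$ and $t\to\infty$,
Eq.~(\ref{eq:master}) reads $q(1-2\Omega_L)-p=-p\,\Pi_L(1)$. With
Eq.~(\ref{eq:mom}) this gives
\begin{equation}
 \Omega_L=\frac{\ave N+\Delta}{2q\,(L+1)} .
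\end{equation}
Hence $\sqrt L\,\Omega_L\to f(x)$ in the limit of Corollary~\ref{cor:fss}.

\section{Behavior away from the critical point}

\subsection{Steady-state density}

For fixed $p<\frac12$, the condition $S_L>0$ fails with exponentially small
probability. For fixed $p>\frac12$, Eq.~(\ref{eq:rec}) gives
$\Pi_L(2j+1)\le(q/p)^j$, so the moments of $N$ stay bounded. Therefore
\begin{equation}
 \lim_{L\to\infty}(\rho,\chi)=
 \begin{cases}(1-2p,\;4pq), & p<\frac12,\\[2pt]
 (0,\;0), & p>\frac12.\end{cases}
\end{equation}
This gives $p_c=\frac12$, $\beta=1$ and $\gamma=0$ directly, without the
finite-size forms (\ref{eq:fss}).

\subsection{Ultimate survival probability}

\begin{theorem}\label{th:surv}
On the infinite line,
\begin{equation}
 P_\infty=\lim_{t\to\infty}P(t)=\max\Bigl\{0,\frac{1-2p}{1-p}\Bigr\}.
 \label{eq:Pinf}
\end{equation}
Starting from one particle, $N\to\infty$ in probability if $p\le\frac12$. If
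$p>\frac12$, then
\begin{equation}
 \lim_{t\to\infty}P_1(2j+1,t)=\Bigl(2-\frac1p\Bigr)\Bigl(\frac qp\Bigr)^j,
 \qquad j=0,1,2,\dots \label{eq:geom}
\end{equation}
\end{theorem}

\begin{proof}
I first show that $P_2(n,t)\to0$ for each even $n\ge2$. A configuration with
$0<Y\le K$ has at most $2K$ particles, and it can be emptied by at most $K$
hops and annihilations. By (a) and (b) it dies within unit time with
probability at least some $c_K>0$. Hence
\[
 c_K\,\Prob_2\{0<Y\le K\}\le P(t)-P(t+1),
\]
and the right side tends to zero because $P(t)$ is monotone. By
Eq.~(\ref{eq:Y}) and Markov's inequality,
\[
 \Prob_2\{N=n,\ Y>K\}\le\frac{n}{2qK}
\]
at all times. Letting $t\to\infty$ and then $K\to\infty$ proves the claim.

For $n=0$, Eq.~(\ref{eq:dist}) reads
\begin{equation}
 q\,[1-P(t)]=p\,[1-P_1(1,t)], \label{eq:pinch}
\end{equation}
so $P_1(1,t)$ has a limit $\kappa$. For $n\ge2$, Eq.~(\ref{eq:dist}) and the
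claim give $P_1(2j+1,t)\to\kappa\,(q/p)^j$ by induction on $j$. These limits
sum to at most one.

If $q\ge p$, this forces $\kappa=0$. Then $N\to\infty$ in probability, and
Eq.~(\ref{eq:pinch}) gives $P_\infty=1-p/q$.

If $q<p$, Eq.~(\ref{eq:mean2}) and $\bar n_2\ge0$ give
$\bar n_1(t)\le1/(p-q)$ for all $t$. No probability escapes to infinity, so
the limits sum to exactly one and $\kappa=1-q/p=2-1/p$.
Equation~(\ref{eq:pinch}) then gives $P_\infty=0$.
\end{proof}

The survival probability and the density thus vanish at the same point and
with the same exponent. The critical process dies out.

\subsection{Relations for the dynamic exponents}

At fixed $t$, $\bar n_1(t)$ is continuous in $p$, since the ring
approximation of Section~\ref{sec:td} is uniform in $p$.
Equation~(\ref{eq:mean}) therefore gives
\begin{equation}
 \frac{\partial\bar n_2(t)}{\partial p}\Big|_{p_c}=-4\,[\bar n_1(t)-1].
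 \label{eq:der}
\end{equation}
At $p_c$, Eqs.~(\ref{eq:two}) and (\ref{eq:frac}) and the Cauchy--Schwarz
inequality $\ave N_2^2\le P(t)\ave{N^2}_2$ give
\begin{equation}
 \frac1{P(t)}\le\bar n_1(t)=\ave Y_2\le Ct\,P(t)+o(1),\qquad t\to\infty .
 \label{eq:ineq}
\end{equation}
The last step uses $Y\le|I_t|$. For a large enough constant $C$, the Poisson
bound makes the contribution of $|I_t|>Ct$ vanish. It follows that
$P(t)\ge c\,t^{-1/2}$ for large $t$ and some $c>0$. So although its mean
population is constant, the cluster does not behave like a critical branching
process, which has $P(t)\propto1/t$.

I have not proved that the dynamic exponents exist. If they do,
Eq.~(\ref{eq:ineq}) gives $\delta\le\eta'\le1-\delta$. With the usual form
$\bar n_2\simeq t^{\eta}\Psi(\Delta t^{1/\nuv})$ and $\Psi'(0)\ne0$,
Eq.~(\ref{eq:der}) gives $\eta'=1/\nuv$.

\section{Rules with four offspring}\label{sec:four}

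Lemma~\ref{lem:G} provides further operators that commute with $Q$. Take
$m=2$ and
\[
 g=DD-q\,AAAA-p\,ADA .
\]
The product rule gives
\begin{align*}
 Q(AAAA)&=-p\,(DAAA-ADAA+AADA-AAAD),\\
 Q(ADA)&=q\,(AADA-ADAA)-p\,(DDA-ADD).
\end{align*}
The operator (\ref{eq:QG}) is then
\[
 W'_+=(ADD\to v)+p\,(AAD\to g)+p\,(ADA\to g),
\]
where
\begin{multline*}
 v=q^2AAAAA+pq\,(DAAA+AADA)+p^2DDA\\ -pq\,AAAD-(q+p^2)ADD .
\end{multline*}
The first term of $v$ is a branching event with four offspring.

\begin{theorem}
For $0\le\epsilon\le\frac12$, the rules $W_++\epsilon W'_+$ define a Markov
process. Theorems~\ref{th:master}--\ref{th:surv} and
Corollary~\ref{cor:fss} remain true when these rules replace $W_+$ and their
mirror image replaces $W_-$.
\end{theorem}

\begin{proof}
The coefficients of $g$ sum to zero, and so do those of $v$. Probability is
therefore conserved.

There are four negative off-diagonal terms. Three of them, $ADD\to AAAD$,
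$ADA\to AAAA$ and $AAD\to AAAA$, each lower the rate of a move $AD\to AAA$ by
$\epsilon pq$. At most two apply to the same move, so its rate is at least
$q(1-2\epsilon p)>0$. The fourth, $AAD\to ADA$, lowers the rate of a hop to
$p(1-\epsilon p)>0$.

All rates are thus nonnegative, and (a) and (b) hold. The new generator
commutes with $Q$ by Lemma~\ref{lem:G} and the reflection argument in
Lemma~\ref{lem:comm}. The earlier proofs used nothing else.
\end{proof}

Within this family, which has the free parameters $r$ and $\epsilon$, the
universality of the static exponents and scaling functions is exact.

\section{Comparison with other studies}

Without its hopping moves, the model (\ref{eq:rules}) with $r=\frac12$ is the
parity-conserving contact process of Inui and Tretyakov \cite{it}. Park
\cite{park20} simulated that process together with the four-offspring BAW and
found the same exponents for both. Hopping by two sites changes neither the
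symmetries nor the two absorbing states. This is my reason for expecting the
present results to describe the whole PC class.

Table~I compares them with earlier values. They confirm Jensen's conjectures
for $\eta$, $\gamma$ and $\beta/\nuh$. For $\beta$ and $\nuh$ they give the
integers that he considered and set aside. They agree with Grassberger's
estimate of $\beta$, and not with the value $1.020(5)$.

If the standard scaling relations \cite{jensen} are assumed, one unknown
$y=\nuv/\nuh$ remains, with $\nuv=2y$ and $\delta=\eta'=1/(2y)$.
Grassberger's $y=1.74106(3)$ then gives $\eta'=0.28718$, and his direct
estimate is $0.28719(5)$. He also observed that the probability for an odd
cluster to consist of a single particle decays with the same exponent as the
survival probability of an even cluster. In the present model the two
probabilities are equal at all times, by Eq.~(\ref{eq:tail}) with $m=1$.

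Jensen's data for surviving samples suggested that $\chi$ grows
logarithmically with $L$ at $p_c$. On odd rings, Eq.~(\ref{eq:crit}) shows
that it tends to a constant. The two ensembles need not share their scaling
functions. The half-normal law and the ratio $\pi/2$ contain no adjustable
parameter apart from the scale of $N$, and they can be tested on odd rings
for any other BAW with conserved parity.

Earlier exact work is of a different kind. The original two-offspring BAW is
solvable but has no active phase at positive hopping rate
\cite{sudbury,blr}. Mussawisade, Santos and Sch\"utz \cite{mss} and Sturm and
Swart \cite{ss} used duality to relate survival probabilities to densities,
which does not fix the exponents. The closest work is that of Swart and
Vrbensk\'y \cite{sv}. From simulations of the one-sided rebellious voter
model they conjectured a critical value $\frac12$, and the same functions as
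in Eq.~(\ref{eq:Pinf}) and in Eq.~(\ref{eq:geom}) with $j=0$. Their model has
different rules, and I make no claim about it here.

Nilpotent supercharges that change the length of a chain, and act between
particular momentum sectors of a ring, are known from quantum spin chains
\cite{yf,hf,hag}. I have borrowed that structure. Johnston \cite{johnston}
found it in an exclusion process that is conjugate to such a chain. Ayyer and
Mallick \cite{am} related the generators of an annihilation process of
different lengths by a transfer matrix. In the present case $G$ is not the
adjoint of $Q$, and the symmetry persists through an absorbing phase
transition.

\section{Summary}

For a family of BAWs with two or four offspring, the substitution
$A\to q\,AA-p\,D$ commutes with the time evolution. It maps the steady state
of an odd ring to a multiple of the vacuum of an even ring, and this fixes
the distribution of the order parameter for every $p$ and every odd $L$. The
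exponents are $\beta=1$, $\gamma=0$, $\eta=0$ and, in the finite-size sense
of Eq.~(\ref{eq:fss}), $\nuh=2$. The argument does not use the values of the
relaxation rates, which is consistent with the numerical finding that these
four exponents are simple while $\nuv/\nuh$ is not. That ratio and the
spatial correlation functions remain open.

\bigskip
\noindent{\bf Table I:} Conjectured values, estimates from the cited
simulations of other PC models, and exact values for the models of this
paper.

\begin{center}
\begin{tabular}{cccc}
\hline\hline
Exponent & Conjecture \cite{jensen} & Simulations & This work\\
\hline
$\beta$ & $13/14$ & 1.020(5) \cite{park20}, 1.000 \cite{gr25} & 1\\
$\nuh$ & $13/7$ & 2.04(1) \cite{park20} & 2\\
$\beta/\nuh$ & $1/2$ & 0.5000(1) \cite{gr25} & $1/2$\\
$\gamma$ & 0 & 0.00(5) \cite{jensen} & 0\\
$\eta$ & 0 & 0.0000(1) \cite{gr25} & 0\\
$\nuv/\nuh$ & $7/4$ & 1.74106(3) \cite{gr25} & not determined\\
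\hline\hline
\end{tabular}
\end{center}

\begin{thebibliography}{99}
\bibitem{dp} H. K. Janssen, Z. Phys. B {\bf 42}, 151 (1981);
P. Grassberger, Z. Phys. B {\bf 47}, 365 (1982).
\bibitem{gkt} P. Grassberger, F. Krause, and T. von der Twer,
J. Phys. A {\bf 17}, L105 (1984).
\bibitem{tt} H. Takayasu and A. Yu. Tretyakov,
Phys. Rev. Lett. {\bf 68}, 3060 (1992).
\bibitem{jensen} I. Jensen, Phys. Rev. E {\bf 50}, 3623 (1994).
\bibitem{park13} S.-C. Park, J. Korean Phys. Soc. {\bf 62}, 469 (2013),
arXiv:1406.7070.
\bibitem{park20} S.-C. Park, Phys. Rev. E {\bf 101}, 052114 (2020),
arXiv:2002.03143.
\bibitem{gr25} P. Grassberger, ``High-precision simulations of the parity
conserving directed percolation universality class in 1+1 dimensions'',
arXiv:2512.02241.
\bibitem{ct} J. L. Cardy and U. C. T\"auber, J. Stat. Phys. {\bf 90}, 1
(1998).
\bibitem{canet} L. Canet, H. Chat\'e, B. Delamotte, I. Dornic, and
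M. A. Mu\~noz, Phys. Rev. Lett. {\bf 95}, 100601 (2005).
\bibitem{open} N. Ara\'ujo, P. Grassberger, B. Kahng, K. J. Schrenk, and
R. M. Ziff, Eur. Phys. J. Spec. Top. {\bf 223}, 2307 (2014).
\bibitem{it} N. Inui and A. Yu. Tretyakov, Phys. Rev. Lett. {\bf 80}, 5148
(1998).
\bibitem{sudbury} A. Sudbury, Ann. Probab. {\bf 18}, 581 (1990).
\bibitem{blr} D. ben-Avraham, F. Leyvraz, and S. Redner,
Phys. Rev. E {\bf 50}, 1843 (1994).
\bibitem{mss} K. Mussawisade, J. E. Santos, and G. M. Sch\"utz,
J. Phys. A {\bf 31}, 4381 (1998).
\bibitem{ss} A. Sturm and J. M. Swart, Ann. Appl. Probab. {\bf 18}, 59
(2008).
\bibitem{sv} J. M. Swart and K. Vrbensk\'y, J. Stat. Phys. {\bf 140}, 873
(2010), arXiv:0911.1266.
\bibitem{yf} X. Yang and P. Fendley, J. Phys. A {\bf 37}, 8937 (2004).
\bibitem{hf} C. Hagendorf and P. Fendley, J. Stat. Phys. {\bf 146}, 1122
(2012).
\bibitem{hag} C. Hagendorf, ``Spin chains with dynamical lattice
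supersymmetry'', arXiv:1207.0357.
\bibitem{johnston} D. A. Johnston, ``Lattice SUSY for the DiSSEP at
$\lambda^2=1$ (and $\lambda^2=-3$)'', arXiv:1906.07765.
\bibitem{am} A. Ayyer and K. Mallick, J. Phys. A {\bf 43}, 045003 (2010).
\end{thebibliography}
\end{document}
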